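\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\lap}{\lessapprox}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Rot}{\mathsf{R}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Finite time blow-up of the $s$-Schr\"odinger maps in all dimensions $n\geq 2$}
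\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for every $s\in(1/2,1)$ and every $n\geq2$ the $s$-Schr\"odinger map equation
\[
\partial_t u=-u\wedge(-\Delta)^su,\qquad u:\R^n\times[0,T)\to\Sp^2,
\]
has solutions which blow up in finite time from smooth initial data that are constant outside a ball. The singularity is asymptotically self-similar. Its profile is a $k$-equivariant map of the plane with $k$ large.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper is about the large data problem for
\begin{equation}\label{eq}
\begin{cases}
\partial_tu=-u\wedge(-\Delta)^su&\text{on }\R^n\times[0,T),\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $u$ takes values in $\Sp^2$ and $s\in(1/2,1)$. The equation conserves $\|u\|_{\dot H^s}$ and is invariant under $u\mapsto u(\mu x,\mu^{2s}t)$. The critical regularity is $n/2$, so \eqref{eq} is energy supercritical when $n\geq2$.

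The endpoint $s=1$ is the Schr\"odinger map equation. Small data in $\dot H^{n/2}$, $n\ge2$, give global solutions by Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}. In the energy critical case $n=2$, blow-up by concentration of a $1$-equivariant harmonic map was found by Merle, Rapha\"el and Rodnianski \cite{MRR} and by Perelman \cite{P}; see also \cite{JXYZ}. Harmonic maps with equivariance index $k\geq3$ are instead asymptotically stable in their symmetry class \cite{GNT}. Self-similar solutions of infinite energy were studied in \cite{GSZ}. The endpoint $s=1/2$ is the half-wave map equation. We refer to \cite{KS,KK,Ma} for small data and to \cite{GL} for large data in one dimension.

Between the endpoints, Dughayshim \cite{D} proved local well-posedness for $n\geq3$ and data which are small in $B^{(n+1)/2}_{2,1}$. Dughayshim and Schikorra \cite{DS} then proved global existence for $n\geq5$ and regular data which are small in $\dot B^{n/2}_{2,1}$. This leaves the question whether large smooth data also give global smooth solutions. To our knowledge, no solution developing a singularity from smooth data has been published for any $s\in(1/2,1)$. We show that the answer is negative in every supercritical dimension.

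For $Q\in\Sp^2$ let $H^\infty_Q$ be the set of $u:\R^n\to\Sp^2$ with $u-Q\in H^j$ for all $j$. Data in $H_Q^\infty$ have a unique maximal solution in this class (Proposition \ref{lwp}). Let $\Rot(\tau)$ be the rotation by the angle $\tau$ about $e_3=(0,0,1)$. Put $z(x)=x$ if $n=2$, and $z(x)=(|x'|-1,x_n)\in\R^2$ for $x=(x',x_n)$ if $n\geq3$.

\begin{theorem}\label{main}
Let $n\geq2$, $s\in(1/2,1)$ and $Q\in\Sp^2$. There is $u_0\in C^\infty(\R^n,\Sp^2)$, equal to $Q$ outside a ball, whose solution $u\in C([0,T):H^\infty_Q)$ has a finite lifespan $T$. Moreover:
\begin{enumerate}
\item The limit $\lim_{t\to T}(T-t)^{\frac1{2s}}\|\nabla u(t)\|_{L^\infty}$ exists and is positive and finite.
\item Let $Q=e_3$. There are $a>0$ and a nonconstant $U\in C^2(\R^2,\Sp^2)$ such that, with $\lambda=(2sa(T-t))^{\frac1{2s}}$ and for every $R>0$,
\[
\sup_{|z(x)|\leq R\lambda}\big|\Rot(-a^{-1}\log\lambda)\,u(x,t)-U(z(x)/\lambda)\big|\to0\qquad\text{as }t\to T.
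\]
\end{enumerate}
\end{theorem}

Replacing $u_0$ by $u_0(\mu\,\cdot)$ with $\mu$ large gives the following.

\begin{corollary}
Let $0<\sigma<n/2$ and $\epsilon>0$. In Theorem \ref{main}(1) one can arrange that $\|u_0-Q\|_{B^\sigma_{2,1}}\le\epsilon$ and $T\leq\epsilon$.
\end{corollary}

Thus the smallness hypotheses of \cite{D,DS} can be neither removed nor replaced by smallness below the scaling regularity. We make no claim about the stability of the blow-up.

The mechanism is as follows. A $k$-equivariant map of the plane with $k$ large has a sharp circular wall, which separates a disc where $u\approx-e_3$ from an exterior where $u\approx e_3$. Because $s<1$, the energy of this configuration increases with its radius. The wall therefore precesses with a frequency inside the continuous spectrum of $(-\Delta)^s$, and it emits waves through the centrifugal barrier. The emission must be paid for by the conserved quantity $\int(1-u_3)$, so the disc shrinks. The emitted amplitude is of size $k^{-k/(2s)+o(k)}$, and a central point of the proof is to bound it from below. Since the equation is nonlocal, no ODE matching is available, and we use a positive test function instead.

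Several ideas come from other problems. Self-similar profiles whose collapse rate is fixed by an exponentially small flux appear for the slightly supercritical NLS in \cite{MRS,BMR}. The linear propagator in self-similar variables is used in \cite{Li}. Our linear theory is an inner--outer gluing in the spirit of \cite{DPW}. Truncating a profile by adjusting finitely many unstable modes follows the scheme of \cite{MRRS}, and placing a lower dimensional singularity on a sphere follows \cite{RS}. The stereographic form of the equation is that of \cite{D}.

\subsection*{Plan of paper}
Section \ref{s:red} reduces the problem to the construction of a profile, Theorem \ref{profile}. Section \ref{s:pre} constructs the wall. Sections \ref{s:res}, \ref{s:non} and \ref{s:lin} contain the resolvent estimates, the nonlinear estimates and the linearized theory. Theorem \ref{profile} is proved in Section \ref{s:prof}. Section \ref{s:en} contains energy estimates, and Section \ref{s:main} derives Theorem \ref{main} from Theorem \ref{profile}.

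\section{Reduction to a profile equation}\label{s:red}
By rotation we take $Q=e_3$. Write $A=(-\Delta)^s$, so that $Af=\mathrm{p.v.}\int K(x-x')(f-f')\,dx'$ with $K(h)=c_{n,s}|h|^{-n-2s}$. Under such integrals a prime means evaluation at the integration variable. For $a>0$ and $t<0$ put
\begin{equation}\label{lam}
\lambda=(-2sat)^{\frac1{2s}},\qquad\tau=-a^{-1}\log\lambda,\qquad\text{so that }d\tau=\lambda^{-2s}dt .
\end{equation}
With $\Lambda=y\cdot\nabla$, the map $\Rot(-\tau)U(x/\lambda)$ solves \eqref{eq} if and only if
\begin{equation}\label{prof}
\mathcal P(U):=a\Lambda U+U\wedge(AU+e_3)=0 .
\end{equation}
Identify $\R^3=\C\times\R$ and use polar coordinates $(r,\vartheta)$ on $\R^2$. A map is $k$-equivariant if it has the form $U=(W(r)e^{ik\vartheta},Z(r))$.

\begin{theorem}\label{profile}
Let $s\in(1/2,1)$ and $M\geq2$. For every sufficiently large integer $k$ there are $a>0$, with $\log a=-(\frac1s+o(1))k\log k$, and a $k$-equivariant solution $U\in C^M(\R^2,\Sp^2)$ of \eqref{prof} such that
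\[
U(0)=-e_3,\qquad|U-e_3|\leq\tfrac12\ \text{ for }|y|\geq2k,\qquad|\nabla^jU|\leq C_k\jp y^{-j}\ \text{ for }j\leq M.
\]
\end{theorem}

Until the end of Section \ref{s:prof} we have $n=2$. We call $f(r)$ a \emph{$k$-mode} when we identify it with $f(r)e^{ik\vartheta}$ for the purpose of taking norms and applying operators. When needed, $A_k$ and $A_0$ denote the action of $A$ on $k$-modes and on radial functions. The Sobolev norms of a $k$-mode are invariant under $f\mapsto\bar f$. The product of two $k$-modes is a radial function, with the usual product estimates.

Let $\theta(r)$ satisfy $\theta(0)=\pi$ and $\theta=0$ for $r\geq2k$; it will be chosen in Section \ref{s:pre}. Put
\[
U_0=(\sin\theta\,e^{ik\vartheta},\cos\theta),\qquad\mathbf e_1=(\cos\theta\,e^{ik\vartheta},-\sin\theta),\qquad\mathbf e_2=(ie^{ik\vartheta},0).
\]
For a $k$-mode $\psi=\psi_1+i\psi_2$ we use the inverse stereographic projection centered at $U_0$,
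\[
U=\Psi(\psi):=\frac{(1-|\psi|^2)U_0+2\psi_1\mathbf e_1+2\psi_2\mathbf e_2}{1+|\psi|^2},
\]
and we define the $k$-mode $\cF(\psi)$ by $\mathcal P(\Psi(\psi))=D\Psi(\psi)(i\cF(\psi))$. We also set
\begin{gather*}
\Gamma=U_0\cdot AU_0=\tfrac12\textstyle\int K|U_0-U_0'|^2,\qquad V=\Gamma+\cos\theta-1,\\
\cF_0=\tfrac12(\cos\theta A_k\sin\theta-\sin\theta A_0\cos\theta-\sin\theta),\\
\cD f=\cos\theta A_k(\cos\theta\,f)-A_kf+\sin\theta A_0(\sin\theta\,f),\\
\cL_-=A_k-1-V,\qquad\cL_+=\cL_-+\cD,\qquad\cL\psi=\cL_+\psi_1+i\cL_-\psi_2,\qquad\cV=\cL-(A-1).
\end{gather*}

\begin{lemma}\label{chart}
\begin{enumerate}
\item The terms of $\cF(\psi)$ containing $a$ are $-ia\Lambda\psi-\frac{ia}2(1+\psi^2)\Lambda\theta$. For $a=0$ we have $\cF(0)=\cF_0$ and $D\cF(0)=\cL$.
\item On the region $r>2k$,
\begin{equation}\label{ric}
\cF(\psi)=-ia\Lambda\psi-\psi+\tfrac12A_kW-\psi A_0Z-\tfrac12\psi^2A_k\bar W .
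\end{equation}
If $\theta$ is replaced by $0$ everywhere, then $\cF(\psi)$ becomes $\cF^0(\psi)=(A-1-ia\Lambda)\psi+\cN(\psi)$, where, regarding $\psi$ as a function on $\R^2$,
\begin{equation}\label{N}
\cN(\psi)=\int K(y-y')\frac{\bar\psi'}{1+|\psi'|^2}(\psi-\psi')^2\,dy' .
\end{equation}
\item We have $\cL_-\sin\theta=2\cos\theta\,\cF_0$ and $\cL_+\Lambda\theta=2s\sin\theta+2(2s+\Lambda)\cF_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The chart satisfies $\Psi\wedge D\Psi\,\xi=D\Psi(i\xi)$ and $\partial_\theta\Psi=D\Psi(\frac12(1+\psi^2))$. For $a=0$ we get $\cF=\frac14(1+|\psi|^2)^2(\partial_1\Psi+i\partial_2\Psi)\cdot(AU+e_3)$, and $\partial_j\Psi=2\mathbf e_j-4\psi_jU_0+O(|\psi|^2)$. This gives (1).

Where $\theta=0$ we have $\psi=W/(1+Z)$. Also $U\wedge AU=(i(ZAW-WAZ),\Im(\bar WAW))$. Differentiating $W/(1+Z)$ in this direction gives \eqref{ric}. If $\theta\equiv0$, the last three terms of \eqref{ric} equal $\int K\frac{(\psi-\psi')(1+\bar\psi'\psi)}{1+|\psi'|^2}$, which gives \eqref{N}.

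The first identity in (3) is the horizontal part of $AU_0+e_3-(1+V)U_0=2\cF_0\mathbf e_1$. For the second, the expression $\cos\theta A_k\sin\theta-\sin\theta A_0\cos\theta$ has linearization $\cL_++\cos\theta$ and is homogeneous of degree $2s$ under dilations. Differentiate along $\theta(\mu r)$ at $\mu=1$.
\end{proof}

\section{Preliminaries}\label{s:pre}
\subsection*{Notation}
Fix an integer $N\geq\max(10,2M+6)$ and let $k\to\infty$. Until the end of Section \ref{s:prof}, implicit constants do not depend on $k$ or $a$ unless we say so. The function $\chi$ is a smooth radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$, and $\chi_R=\chi(\cdot/R)$. Unlabelled norms are $L^2$ norms. We use the spaces of $k$-modes
\[
X=\jp y^{-1}H^{N+2s},\qquad Y=\jp y^{-2}H^N .
\]
Lemma \ref{ring} below defines a number $\ve$ with $\log\ve\sim-\frac1{2s}k\log k$. We write $F\lap G$ if for every $\eta>0$ one has $F\leq\ve^{-\eta}G$ for all large $k$. This notation absorbs factors such as $k^C$ and $(C\log k)^k$.

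From $[A,b]f=fAb-\int K(b-b')(f-f')$ we obtain, in any dimension,
\begin{equation}\label{comm}
\|[A,b]f\|\lesssim\|Ab\|_{L^\infty}\|f\|+\|\nabla b\|_{L^\infty}\|f\|_{H^\sigma},\qquad\sigma>2s-1 .
\end{equation}
In particular $\sigma=s$ is allowed. Since $2s>1$, first order terms are of lower order in the interior elliptic estimates for $A$.

\subsection{The flat wall}
On $\R$ let $T_0=(-\partial_x^2)^s$ and $T_1=(1-\partial_x^2)^s$. By subordination, $T_0f=\int K_0(x-x')(f-f')$ and $T_1f=f+\int K_1(x-x')(f-f')$, where $K_0,K_1$ are positive, even and strictly decreasing in $|x|$. For $0\leq\delta<1$ let $H^m_\delta$ have the norm $\|\cosh(\delta x)f\|_{H^m}$ or the norm $\|(1+e^{\delta x})f\|_{H^m}$. We use both choices.

\begin{lemma}\label{wall}
There is a smooth $\theta_*:\R\to(0,\pi)$, decreasing from $\pi$ to $0$, with the following properties. Put $p=\sin\theta_*$, $q=\cos\theta_*$ and $\mu_*=pT_1p+qT_0q$.
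\begin{enumerate}
\item $T_1p=\mu_*p$ and $T_0q=\mu_*q$. Moreover $\mu_*>0$ and $\mu_*\to0$ at infinity. The functions $p$ and $\partial_x\theta_*$, and all their derivatives, are $O(e^{-\delta|x|})$ for every $\delta<1$.
\item The operators $L_+f=qT_1(qf)+pT_0(pf)-\mu_*f$ and $L_-=T_1-\mu_*$ have kernels $\R\,\partial_x\theta_*$ and $\R p$. The maps $(f,b)\mapsto L_\pm f-bp$ are isomorphisms from $\{f\in H^{m+2s}_\delta:f\perp\ker L_\pm\}\times\R$ onto $H^m_\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Minimize $\langle T_1p,p\rangle+\|q\|_{\dot H^s}^2$ over continuous maps $(p,q):\R\to\Sp^1$ with $p$ even and $q$ odd. As $s>1/2$, the infimum is finite and minimizing sequences are bounded in $C^{s-1/2}$. So a minimizer exists, and $|p(0)|=1$. We may assume $p\geq0$, and $q\geq0$ on $(0,\infty)$. Then
\[
\|q\|_{\dot H^s}^2=\|1-|q|\|_{\dot H^s}^2+4\iint_{x,x'>0}K_0(x+x')q(x)q(x').
\]
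Symmetric decreasing rearrangement of $p$ also rearranges $1-|q|$. It does not increase $\langle T_1p,p\rangle$ or the first term on the right \cite{AL}. It does not increase the second term either, because $K_0(x+x')$ decreases in each variable. So we may take $q$ nondecreasing.

The Euler--Lagrange equations are those in (1), with
\[
\mu_*=p^2+\tfrac12\textstyle\int K_1(p-p')^2+\tfrac12\int K_0(q-q')^2\in L^1.
\]
If $\mu_*\in L^{r_1}$, elliptic regularity and Sobolev embedding give $\mu_*\in L^{r_2}$ whenever $r_2\ge r_1$ and $1/r_2>2/r_1-2s$. After finitely many steps $\mu_*$ is bounded. Schauder estimates then give smoothness with bounded derivatives, and hence $\mu_*\to0$. The strong maximum principle gives $p>0$. The kernel of $T_1^{-1}$ is integrable against $e^{\delta|x|}$, so $p=T_1^{-1}(\mu_*p)$ gives the decay.

We use the Perron--Frobenius principle in the following form. A symmetric operator of the above type with strictly negative off-diagonal kernel and a nontrivial nonnegative null solution is nonnegative; the solution is positive, and if it has finite energy it spans the kernel. This settles $L_-$. The operator $L_+$ preserves parity. On even functions, viewed on $(0,\infty)$, its off-diagonal kernel is
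\[
-qq'\big(K_1(x-x')-K_1(x+x')\big)-pp'\big(K_0(x-x')+K_0(x+x')\big)<0 .
\]
So $\partial_x\theta_*$ is negative and spans the even kernel. For odd $f$,
\[
\langle L_+f,f\rangle=\langle L_-(qf),qf\rangle+\langle(T_0-\mu_*)(pf),pf\rangle .
\]
The second term is nonnegative, by the same principle applied to $T_0-\mu_*$ on odd functions with the positive solution $q$. Hence $L_+f=0$ forces $qf=cp$, and evaluating at $x=0$ gives $f=0$.

Finally, $T_1:H^{m+2s}_\delta\to H^m_\delta$ is an isomorphism. The operators $L_\pm-T_1$ are of lower order with decaying coefficients, hence compact. So $L_\pm$ is Fredholm of index zero. As $\int p\,\partial_x\theta_*=-2$ and $\int p^2>0$, the function $p$ is not in the range of $L_\pm$.
\end{proof}

\subsection{The circular wall}
In the variable $x=k\log(r/r_0)$, for any $r_0>0$, the operators $T_1^k=(r/k)^{2s}A_k$ and $T_0^k=(r/k)^{2s}A_0$ are Fourier multipliers. Their symbols come from the classical formula
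\[
A_m r^{-b}=2^{2s}\frac{\mathbf\Gamma(\frac{m+b}2+s)\,\mathbf\Gamma(\frac{m-b}2+1)}{\mathbf\Gamma(\frac{m+b}2)\,\mathbf\Gamma(\frac{m-b}2+1-s)}\,r^{-b-2s},\qquad m=k,0,\quad b=-ik\xi,
\]
where $\mathbf\Gamma$ is Euler's function. By Stirling's formula they are
\begin{equation}\label{symb}
(1+\xi^2)^s(1+O(k^{-1}))\ \ \text{for }|\Im\xi|\leq\delta<1,\qquad\quad|\xi|^{2s}+O(k^{-1}|\xi|^{2s-1})\ \ \text{for }\xi\in\R,
\end{equation}
respectively. The off-diagonal kernel of $A_k$ is negative, because the heat kernel on $k$-modes is positive.

\begin{lemma}\label{ring}
For large $k$ there are $r_0\approx k^{1-\frac1{2s}}$ and a function $\theta$, vanishing for $r\geq2k$, such that the following holds with $\ve:=(r_0/k)^k$.
\begin{enumerate}
\item $\sin\theta\geq0$, and $\|\cosh(\delta x)(\theta-\theta_*)\|_{H^m}\to0$ for all $m$ and all $\delta<1$.
\item $\|\cF_0\|_Y+\|\Lambda\cF_0\|_Y\lap\ve$.
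\item $(r/k)^{2s}\Gamma\to\mu_*$ uniformly in $x$, and $|V|\lesssim r_0^2r^{-2-2s}$ for $r\geq4r_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde\chi=\chi(e^{x/k}k^{-\frac1{2s}}\log k)$. The function $\tilde\chi e^{2sx/k}$ and its derivatives are $o(k)$. We solve
\begin{equation}\label{trunc}
\cos\tilde\theta\,T_1^k\sin\tilde\theta-\sin\tilde\theta\,T_0^k\cos\tilde\theta=\nu\tilde\chi e^{2sx/k}\sin\tilde\theta,\qquad\tilde\theta=\theta_*+f,\quad f\perp\partial_x\theta_*,
\end{equation}
for $(f,\nu)\in H^{m+2s}_\delta\times\R$, with the weight $\cosh\delta x$. By \eqref{symb} the error at $(0,0)$ is $O(1/k)$ in $H^m_\delta$. Here $(T_0^k-T_0)q=O(1/k)$ in $W^{m,\infty}$, because $|\xi|^{2s-2}$ is locally integrable. On any ball of radius $C/k$ the derivative of the equation differs by $o(1)$ from $(f,\nu)\mapsto L_+f-\nu p$. Lemma \ref{wall} and the contraction principle give a solution of size $O(1/k)$. By uniqueness it does not depend on $m$ and $\delta$ once $k$ is large.

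To find the sign of $\nu$, set $r=e^{x/k}$ for the moment and $\tilde U=(\sin\tilde\theta e^{ik\vartheta},\cos\tilde\theta)$. Equation \eqref{trunc} says that $A\tilde U+k^{2s}\nu\tilde\chi e_3$ is parallel to $\tilde U$. Pairing with $\Lambda\tilde U$ gives
\[
(1-s)\|\tilde U\|_{\dot H^s}^2=k^{2s}\nu\int\tilde\chi\,\Lambda\cos\tilde\theta\,dy=k^{2s}\nu\,(4\pi+o(1)).
\]
The horizontal part of $\tilde U$ alone contributes $2\pi k^{2s-1}(\langle T_1p,p\rangle+o(1))$ to $\|\tilde U\|_{\dot H^s}^2$. Hence $\nu>0$ and $\nu\approx1/k$.

Now set $r_0=k\nu^{\frac1{2s}}$, so that $\nu e^{2sx/k}=(r/k)^{2s}$. Then $\tilde\chi=\chi_{r_2}$ with $r_2\approx k/\log k$. Put $\theta=\chi_k\tilde\theta$. By \eqref{trunc}, $\cF_0$ consists of $-\frac12(1-\chi_{r_2})\sin\tilde\theta$ and of terms containing $\theta-\tilde\theta$. These two functions are supported in $r\geq r_2$, where they and their $x$-derivatives are $O((r_0/r)^{\delta k})$ for every $\delta<1$. This gives (2). The first part of (3) follows from \eqref{symb}. The second follows from the integral formula for $\Gamma$, since $U_0-e_3=O((r_0/r)^{k/2})$ for $r\geq r_0$.

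Finally, $T_1^k\sin\tilde\theta=\tilde\mu\sin\tilde\theta$ with $\tilde\mu\to\mu_*$ uniformly. At a negative minimum of $\sin\tilde\theta$ we would have $\tilde\mu\geq T_1^k1=1+o(1)$. Such a point lies in a fixed compact set, where $\sin\tilde\theta>0$. Thus $\sin\tilde\theta\geq0$, and $\sin\theta\geq0$.
\end{proof}

From now on $\theta,r_0,r_2,\ve$ are as in this lemma and its proof, and $\ve^3\leq a\leq\ve$. In particular $\log(1/a)\lesssim k\log k$.

\section{Main estimates for the outgoing resolvent}\label{s:res}
Let $t(\tau)=(1-e^{-2sa\tau})/(2sa)$. For a $k$-mode $G\in H^N$ define
\[
\mathcal S(\tau)G=(e^{-it(\tau)A}G)(e^{-a\tau}\,\cdot),\qquad\cR G=i\int_0^\infty e^{i\tau}\mathcal S(\tau)G\,d\tau .
\]
The integral converges locally uniformly, because $k$-modes vanish at the origin. Since $\partial_\tau\mathcal S=-i(A-ia\Lambda)\mathcal S$, we have $(A-1-ia\Lambda)\cR G=G$. Fix
\[
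\beta=(2s-1)/20,\qquad\gamma=\beta/10,
\]
and define
\begin{align*}
\|\psi\|_E&=\|\psi\|_{W^{N-4,\infty}}+\|\jp{ay}\nabla\psi\|_{L^\infty},\\
\|\psi\|_D&=\|\nabla\psi\|_{L^{2+\gamma}}+\|\nabla^2\psi\|_{H^{N-2}}+\|\jp{ay}^{-1}|\nabla|^{2s-2}\nabla^{N+1}\psi\|,\\
\|\psi\|_*&=\|\psi\|_{L^\infty}+\sup_{|y|\leq1/a}\|\psi\|_{H^{N+2s}(B_1(y))}+a\|\nabla^2\psi\|_{H^{N-2}} .
\end{align*}
All three norms are controlled by $\|\psi\|_X$. As $2s>1$,
\begin{equation}\label{wt}
\|\jp y^{-2s}\psi\|_{H^N}\lesssim\|\psi\|_* .
\end{equation}

\begin{lemma}\label{res}
We have $\|\cR G\|_E+\|\cR G\|_*\lesssim a^{-1/2}\|G\|_{H^N}$ and $\|\cR G\|_D\lesssim a^{-1}\|G\|_{H^N}$.
\end{lemma}
\begin{proof}
Let $g=\cR G$. Since $\|\mathcal S(\tau)G\|_{\dot H^\sigma}=e^{-a(\sigma-1)\tau}\|G\|_{\dot H^\sigma}$, we have $\|g\|_{\dot H^\sigma}\lesssim a^{-1}\|G\|_{\dot H^\sigma}$ for each $\sigma>1$. This bounds the first two terms of $\|g\|_D$. For the third, apply $|\nabla|^{-2}\nabla^{N+1}$ to $Ag=g+G+ia\Lambda g$. This operator is homogeneous of degree $N-1$, and $\jp{ay}^{-1}|a\Lambda f|\leq|\nabla f|$.

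The phase $\phi(\tau)=\tau-t(\tau)|\xi|^{2s}+e^{-a\tau}y\cdot\xi$ satisfies
\[
\phi''+a\phi'=a+(2s-1)ae^{-2sa\tau}|\xi|^{2s}\geq a .
\]
So $\{|\phi'|<1/2\}$ is an interval on which $\phi''>a/2$. Also $\phi''$ changes sign at most once. By van der Corput's lemma,
\begin{equation}\label{vdc}
\Big|\int_Ie^{i\phi}\,d\tau\Big|\lesssim a^{-1/2}\qquad\text{for all intervals $I$ and all }y,\xi .
\end{equation}
The same holds with a monotone amplitude bounded by $1$. Writing $G$ as a Fourier integral, we get $\|g\|_{W^{N-2,\infty}}\lesssim a^{-1/2}\|G\|_{H^N}$. The weighted bound in $\|g\|_E$ follows from $|y||\nabla g|\leq|\Lambda g|+k|g|$ and $ia\Lambda g=Ag-g-G$. For $|y|\lesssim1/a$ the operator $a\Lambda$ has bounded coefficients, so interior regularity gives the bound on $\|g\|_*$.
\end{proof}

Let $\hat f(\rho)=\int_0^\infty J_k(r\rho)f(r)r\,dr$ be the Hankel transform. Define the real $k$-mode $\zeta$ by taking for $\hat\zeta$ a fixed real function in $C_c^\infty((1/2,2))$ with $\hat\zeta(1)=1$. Then $\|\jp{y/k}^j\zeta\|\lesssim1$ for each $j$. Put $f_a=\cR\zeta$. This is the outgoing wave.

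\begin{lemma}\label{wave}
For each $j$ we have $\|f_a\|_{W^{j,\infty}}\lesssim\log(1/a)$, $\|f_a\|_D\lesssim a^{-1/2}$, and
\begin{gather}
|\nabla^jf_a|+\jp{ay}|\nabla f_a|\lap\jp y^{-1/8}+a^{1/8},\label{fdec}\\
\Im\int f_a\bar\zeta\,dy=\frac{\pi^2}s+o(1).\label{flux}
\end{gather}
In particular $\|f_a\|_E+\|f_a\|_*\lap1$.
\end{lemma}
\begin{proof}
Let $\Phi(\rho)=\rho^{2s}/(2s)-\log\rho$. A change of variables in the definition of $\cR$ gives
\[
f_a(r)=\frac ia\int_0^2e^{i\Phi(\rho)/a}B(\rho)J_k(r\rho)\frac{d\rho}\rho,\qquad B(\rho)=\int_\rho^\infty e^{-i\Phi(\rho')/a}\hat\zeta(\rho')\rho'\,d\rho' .
\]
The only critical point of $\Phi$ is $\rho=1$, and it is nondegenerate. So $B=B(0)1_{\rho<1}+B_1$, with $|B(0)|\lesssim\sqrt a$ and $|B_1|\lesssim\min(\sqrt a,a/|\rho-1|)1_{[1/2,2]}$. By Plancherel, $\|f_a\|_{\dot H^\sigma}\lesssim a^{-1/2}$ for $\sigma>1$, which bounds $\|f_a\|_D$. Moreover
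\[
|f_a(r)|\lesssim\log(1/a)\sup_{1/2\leq\rho\leq2}|J_k(r\rho)|+a^{-1/2}\Big|\int_0^1e^{i\Phi/a}J_k(r\rho)\frac{d\rho}\rho\Big| .
\]
Insert $J_k(\sigma)=\frac1{2\pi}\int_0^{2\pi}e^{i(\sigma\sin\alpha-k\alpha)}d\alpha$ and put $\rho=e^{-a\tau}$. By \eqref{vdc} the last term is $O(1)$.

Now let $4\leq R\leq1/a$ and $r\geq R$. Where $r\rho\leq R^{1/2}$ we have $|\phi'|\geq1/4$, so this range contributes $O(a^{1/2})$. For the remaining range, integrate by parts in $\alpha$ where $|\cos\alpha|\gtrsim R^{-1/8}$. This gives
\[
J_k(\sigma)=\int e^{i\sigma\sin\alpha}\big(b_0(\alpha)+\sigma^{-1}b_1(\alpha)\big)d\alpha,\qquad\|b_0\|_{L^1}\lesssim R^{-1/8},\quad\|b_1\|_{L^1}\lesssim kR^{1/4}.
\]
Using this for $\sigma=r\rho\geq R^{1/2}$, together with \eqref{vdc}, we get $|f_a(r)|\lap R^{-1/8}$. The spectrum of $f_a$ lies in $B_2$. So $\nabla^jf_a$ and $Af_a$ are convolutions of $f_a$ with kernels that are $O(\jp y^{-2-2s})$, and they obey the same bounds. The equation for $f_a$ then bounds $a\Lambda f_a$, and \eqref{fdec} follows.

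Finally,
\[
\int f_a\bar\zeta\,dy=2\pi i\int_0^\infty\!\!\int e^{i\tau-it(\tau)\rho^{2s}}\hat\zeta(\rho)\hat\zeta(e^{-a\tau}\rho)\rho\,d\rho\,d\tau .
\]
The inner integral is independent of $k$. It vanishes unless $e^{a\tau}\leq4$, and it is $O(\jp\tau^{-2})$ uniformly in $a$. The limit as $a\to0$ is $2\pi\int\hat\zeta^2(\rho^{2s}-1-i0)^{-1}\rho\,d\rho$, whose imaginary part is $\pi^2/s$.
\end{proof}

\section{Nonlinear estimates}\label{s:non}
Define $\cK$ by
\begin{equation}\label{exp}
\cF(\psi)=(A-1-ia\Lambda)\psi+\cN(\psi)+\cF_0+\cV\psi+\cK(\psi).
\end{equation}

\begin{lemma}\label{K}
We have $\|\cV\psi\|_Y\lap\|\psi\|_*$. If $\|\psi\|_*\leq1$, then $\|\cK(\psi)\|_Y\lap a+\|\psi\|_*^2$.
\end{lemma}
\begin{proof}
Consider $\cF-\cF^0$. By Lemma \ref{chart}(1), its part containing $a$ is compactly supported and $\lap a$ in $Y$. So let $a=0$ in the formulas. On $B_{5k}$, both $\cF$ and $\cF^0$ are smooth maps from the unit ball of $\|\cdot\|_*$ to $H^N(B_{5k})$, with derivatives bounded by powers of $k$. The two maps $\Psi(\psi)$, built with $\theta$ and with $0$, agree outside $B_{2k}$. So by \eqref{ric}, for $r\geq4k$ the difference $\cF-\cF^0$ is a quadratic polynomial in $\psi(y)$. Its coefficients are convolutions of $K$ with smooth functions of $\psi$ supported in $B_{2k}$, and they decay like $r^{-2-2s}$ with all derivatives. By \eqref{wt}, $\cF-\cF^0$ is a $C^2$ map into $Y$ with bounds $\lap1$. Its value at $0$ is $\cF_0$ and its derivative there is $\cV$. Taylor's formula finishes the proof.
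\end{proof}

\begin{lemma}\label{cubic}
If $\|\psi\|_E\leq1$, then $\|\cN(\psi)\|_{H^N}\lesssim\|\psi\|_E^{2-\gamma}(1+\|\psi\|_D)^2$.
\end{lemma}
\begin{proof}
Write $E,D$ for the two norms, $m=\bar\psi/(1+|\psi|^2)$, and $\delta_hf=f-f(\cdot-h)$. Then
\[
\|\delta_h\psi\|_{L^4}^2\lesssim(\min(1,|h|)E)^{1-\gamma/2}(|h|D)^{1+\gamma/2}.
\]
This is integrable against $K$, because $1+\gamma/2<2s$. So $\|\cN(\psi)\|$ has the claimed bound.

A derivative of order $N$ of $\cN(\psi)$ is a sum of terms $\int K\,(\partial^{\alpha_0}m)'\,\delta_h\partial^{\alpha_1}\psi\,\delta_h\partial^{\alpha_2}\psi\,dh$ with $|\alpha_1|\geq|\alpha_2|$. Put the factor with most derivatives in $L^2$ and the others in $L^\infty$. Each difference gains $\min(1,|h|)$ at the price of one derivative. This bounds all terms except the one with $|\alpha_1|=N$. In that term let $f=\partial^{\alpha_1}\psi$ and expand
\[
m'\,\delta_h\psi=m\,\nabla\psi\cdot h+O\big(E^2\min(|h|,|h|^2)\big).
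\]
The remainder contributes $O(E^2\|f\|)$. The main part is a constant times $m\,\nabla\psi\cdot|\nabla|^{2s-2}\nabla f$. Its norm is $O(E^2D)$, since the weights $\jp{ay}^{\pm1}$ cancel.
\end{proof}

Let $a_\pm=\ve^{2\mp\gamma}$. Let $\mathcal C$ be the set of $(\varphi,c,G,a)\in X\times\C\times H^N\times\R$ with
\[
\|\varphi\|_X\leq\ve^{1-\gamma},\qquad|c|\leq\ve^{1-\gamma},\qquad\|G\|_{H^N}\leq\ve^{2+\beta},\qquad a_-\leq a\leq a_+ .
\]
To each point of $\mathcal C$ we associate $g=\cR G$ and $\psi=\varphi+cf_a+g$.

\begin{proposition}\label{nonl}
On $\mathcal C$ we have
\[
\|g\|_E+\|g\|_*\lesssim\ve^{1+\beta-\gamma/2},\qquad\|\psi\|_E+\|\psi\|_*\lap\ve^{1-\gamma},\qquad\|\cN(\psi)\|_{H^N}\lap\ve^{2+2\beta-8\gamma}.
\]
\end{proposition}
\begin{proof}
The first two bounds, and $\|\psi\|_D\lesssim\ve^{-2\gamma}$, follow from Lemmata \ref{res} and \ref{wave}. Let $R=\ve^{-8\beta}$ and $\psi^\flat=(1-\chi_R)\psi$. By \eqref{fdec} and the weight in $X$, we have $\|\psi^\flat\|_E\lap\ve^{1+\beta-\gamma}$. Also $\|\psi^\flat\|_D\lesssim\|\psi\|_D+R\|\psi\|_*\lesssim\ve^{-2\gamma}$. Lemma \ref{cubic} gives the claimed bound for $\cN(\psi^\flat)$.

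It remains to see that $\|\cN(\psi)-\cN(\psi^\flat)\|_{H^N}\lesssim R\|\psi\|_*^3$, which is smaller. On each unit ball in $B_{5R}$, $\cN$ is a smooth map into $H^N$ for the norm $\|\cdot\|_*$, and it vanishes to third order at $0$. Outside $B_{4R}$, the difference is a quadratic polynomial in $\psi(y)$. The coefficient of $\psi^j$ and its derivatives are $O(R^2r^{-2-2s}\|\psi\|_{L^\infty}^{3-j})$, and we conclude by \eqref{wt}.
\end{proof}

\section{The linearized operator}\label{s:lin}
\subsection{Solvability}
\begin{proposition}\label{solve}
For $S\in Y$ there are $\varphi\in X$, $c\in\C$ and $b\in\R$, given by a real-linear operator of $S$, such that
\begin{equation}\label{lin}
\cL\varphi+c\zeta+\cV(cf_a)=S+ib\sin\theta,\qquad\|\varphi\|_X+|c|+|b|\lap\|S\|_Y .
\end{equation}
As an operator into $L^2\times\C\times\R$, it depends continuously on $a$.
\end{proposition}
\begin{proof}
We first work with the norm $\|S\|_0=\|\jp{y/k}^2S\|$. Assume $\|S\|_0=1$, so that $\|\partial_\rho^j\hat S\|\lesssim k^j$ for $j\leq2$.

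\emph{Outer problem.} Put $c=\hat S(1)$ and $\varphi_o=(A-1)^{-1}(S-c\zeta)$. The transform of $S-c\zeta$ vanishes at $\rho=1$. The Sobolev and Hardy inequalities in $\rho$ give
\[
|c|\lesssim k^{1/2},\qquad\|\varphi_o\|\lesssim k,\qquad\|\jp y\varphi_o\|_{H^{2s}}\lesssim k^C .
\]
Let $r_1=k^{0.95}$ and $f=\varphi_o+cf_a$. For $r>r_1$, $\cV f$ consists of three parts:
\begin{itemize}
\item the term $-Vf$;
\item the part of $A((\cos\theta-1)\Re f)$ coming from $B_{r_1/2}$, which is $O(r^{-2-2s}\|(1-\cos\theta)f\|_{L^1})$;
\item terms containing $\theta$ at radii $\geq r_1/2$, which are $O(2^{-k})$ in $\|\cdot\|_0$.
\end{itemize}
By Lemmata \ref{ring}(3) and \ref{wave},
\begin{equation}\label{small}
\|1_{r>r_1}\cV f\|_0\lesssim r_1^{-1-2s}\big(r_0\|\varphi_o\|+r_0^2|c|\log(1/a)\big)\lesssim k^{2.65-2s-1/s}\log k .
\end{equation}
This tends to zero, because $2s+1/s\geq2\sqrt2$. Also $\|1_{r\leq r_1}\cV f\|\lap1$.

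\emph{Inner problem.} Let $\cL^{\rm in}=\cL+(1-\chi_{r_2})\cos\theta$. By \eqref{symb} and Lemma \ref{ring}, the two components of $(r/k)^{2s}\cL^{\rm in}$ converge to $L_\pm$ as operators $H^{2s}_\delta\to H^0_\delta$, now with the weight $1+e^{\delta x}$. Also $(r/k)^{2s}\sin\theta=(r_0/k)^{2s}(p+o(1))$ in $H^0_\delta$. By Lemma \ref{wall}(2) we can solve
\[
\cL^{\rm in}\varphi_i=-1_{r\leq r_1}\cV f+(b_1+ib_2)\sin\theta,
\]
with the same solution for $\delta=0$ and $\delta=1/2$. The first choice gives $\|\varphi_i\|_{L^2(dx)}+|b_1|+|b_2|\lap1$. The second gives $\|e^{x/2}\varphi_i\|_{L^2(dx)}\lap(r_1/r_0)^{k/2}$. Therefore
\begin{equation}\label{small2}
\|1_{r\geq r_2}\varphi_i\|_0\lap(r_1/r_2)^{k/2}\leq\ve^{1/50}.
\end{equation}

\emph{Gluing.} Let $\varphi=\varphi_o+\varphi_i-\frac{b_1}{2s}\Lambda\theta$ and $b=b_2$. By Lemma \ref{chart}(3), the equation in \eqref{lin} holds up to the error
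\[
1_{r>r_1}\cV f-(1-\chi_{r_2})\cos\theta\,\varphi_i-\tfrac{b_1}s(2s+\Lambda)\cF_0 .
\]
By \eqref{small}, \eqref{small2} and Lemma \ref{ring}(2), this is $o(1)$ in $\|\cdot\|_0$. A Neumann series gives an exact solution with $\|\jp y\varphi\|+|c|+|b|\lap1$. It depends on $a$ only through $\cV f_a$ and $\cV(if_a)$, which are continuous in $a$ for $\|\cdot\|_0$ by dominated convergence. The equation holds across the origin, since a distribution of order less than $k$ supported there cannot be a nonzero $k$-mode.

Finally, with $W_0=\sin\theta\,e^{ik\vartheta}$ we have $\cD=\cos\theta\,[A,\cos\theta]+W_0[A,\bar W_0]$. By \eqref{comm}, $\cV$ and $[A,\jp y]$ have order at most $s$, with bounds polynomial in $k$. Elliptic regularity for $\jp y\varphi$ and Lemma \ref{K} now give the estimate in $X$.
\end{proof}

\subsection{A positive test function}
The next lemma will force the wall to radiate. Let $\omega(r)=\min(r,k)^k$ and $\tilde V=V1_{r>\sqrt k}$. Note that $4r_0\leq\sqrt k$ for large $k$.

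\begin{lemma}\label{test}
There is a real $k$-mode $J$ with $(A-1-\tilde V)J=0$, $|J|\leq2\omega$, and $J\geq r^k/2$ for $r\leq\sqrt k$. If $f\in H^2$ is a real $k$-mode with $\cL_-f\in L^1$, then
\begin{equation}\label{pair}
\int J\,\cL_-f\,dy=-\int_{r\leq\sqrt k}JVf\,dy .
\end{equation}
\end{lemma}
\begin{proof}
Cauchy's formula on the slit plane gives
\[
\frac1{\rho^{2s}-1}=\frac1{s(\rho^2-1)}+\frac1\pi\int_0^\infty\frac{t^s\sin\pi s}{|t^se^{i\pi s}-1|^2}\,\frac{dt}{t+\rho^2}.
\]
Let $\mathcal G_+$ be the multiplier given by the last term. It preserves positivity of $k$-modes. As $-\Delta\omega\geq0$ in the sense of $k$-modes, we have $(t-\Delta)^{-1}\omega\leq\omega/t$. Hence $\mathcal G_+\omega\leq(\frac1s-1)\omega$.

For the Helmholtz part use the Volterra inverse $\mathcal G_0f(r)=-\int_0^r\mathsf y(r;r')f(r')r'dr'$ of $-\Delta-1$. Here, with a dot denoting $r\partial_r$,
\[
\ddot{\mathsf y}=(k^2-r^2)\mathsf y,\qquad\mathsf y(r';r')=0,\qquad\dot{\mathsf y}(r';r')=1.
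\]
For $r'\leq r\leq k$, comparison gives $0\leq\mathsf y,\dot{\mathsf y}\leq(r/r')^k$. For $r\geq k$, the quantity $e=\mathsf y^2+\dot{\mathsf y}^2/(1+r^2-k^2)$ satisfies $\dot e\leq e\,(r^2-k^2)^{-1/2}$, and $\int_k^\infty(r^2-k^2)^{-1/2}dr/r=\pi/(2k)$. Thus $|\mathsf y(r;r')|\lesssim\omega(r)/\omega(r')$ for all $r\geq r'$.

It follows that the norm of $J\mapsto(s^{-1}\mathcal G_0+\mathcal G_+)(\tilde VJ)$ on $\omega L^\infty$ is at most a constant times
\[
\|\tilde V\|_{L^1}+\|\tilde V\|_{L^\infty}\lesssim r_0^2k^{-s}\approx k^{2-s-1/s}\to0 .
\]
The function $j_k=2^kk!J_k$ satisfies $|j_k|\leq\omega$, and $j_k\geq\frac34r^k$ for $r\leq\sqrt k$. We solve $J=j_k+(s^{-1}\mathcal G_0+\mathcal G_+)(\tilde VJ)$ by a Neumann series, and obtain $|J-j_k|\leq o(1)\omega$. The multiplier $(\rho^{2s}-1)/(\rho^2-1)$ has an integrable kernel. So the factorization above applies to bounded functions and gives $(A-1)J=\tilde VJ$.

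For \eqref{pair}, test this equation with $\chi_Rf$. The formula preceding \eqref{comm} gives $\|[A,\chi_R]f\|_{L^1}\lesssim\|f\|_{H^1}$ uniformly in $R\geq1$. The left side tends to zero for $f\in C_c^\infty$, hence for all $f\in H^1$.
\end{proof}

\section{Proof of Theorem \ref{profile}}\label{s:prof}
\textbf{Step 1: a fixed point.}
Given a point of $\mathcal C$, let $(\tilde\varphi,\tilde c,b)$ be given by Proposition \ref{solve} with $S=-\cF_0-\cV g-\cK(\psi)$. Put
\[
\tilde G=ia\Lambda\varphi-\cN(\psi),\qquad\tilde a=\text{the point of $[a_-,a_+]$ closest to }a-b .
\]
By Lemmata \ref{ring}, \ref{K} and Proposition \ref{nonl}, we have $\|S\|_Y\lap\ve$ and $\|\tilde G\|_{H^N}\lap\ve^{2+2\beta-8\gamma}$. So $(\varphi,c,G,a)\mapsto(\tilde\varphi,\tilde c,\tilde G,\tilde a)$ maps $\mathcal C$ into itself.

The set $\mathcal C$ is convex, and it is compact and metrizable in the weak topology. Along a weakly convergent sequence in $\mathcal C$, the functions $g$ and $\psi$ converge pointwise, by dominated convergence in the definition of $\cR$. They are bounded in $W^{3,\infty}$, so they converge in $C^2_{\rm loc}$. Hence $S$ and $\tilde G$ converge as distributions, and, being bounded, weakly in $Y$ and $H^N$. So the map is weakly continuous, and the Schauder--Tychonoff theorem gives a fixed point. By \eqref{exp} and \eqref{lin} it satisfies
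\begin{equation}\label{fp}
\cF(\psi)=ib\sin\theta,\qquad\|\varphi\|_X+|c|+\|\psi\|_E\lap\ve .
\end{equation}
Moreover one of the following holds:
\begin{equation}\label{alt}
b=0,\qquad\text{or}\quad a=a_-\text{ and }b>0,\qquad\text{or}\quad a=a_+\text{ and }b<0 .
\end{equation}

\textbf{Step 2: the wall radiates.}
We claim that $\ve\lap|c|$. Let $\varphi_1=\Re\varphi$. The real part of \eqref{lin} reads $\cL_+\varphi_1=-\cF_0+S'$, where $\|S'\|_{L^1}\lesssim\|S'\|_Y\lap|c|+\ve^{1+\beta/2}$. By Lemma \ref{chart}(3),
\[
\cL_-(\sin\theta+2\varphi_1)=2(\cos\theta-1)\cF_0-2\cD\varphi_1+2S' .
\]
We insert this in \eqref{pair}, with $f=\sin\theta+2\varphi_1$, and estimate each term. Recall that $r^k=r_0^ke^x$ and $dy=2\pi r^2dx/k$.

The main term is $\int_{r\leq\sqrt k}JV\sin\theta$, where $V=\Gamma-(1-\cos\theta)$. The functions $J$, $\Gamma$ and $\sin\theta$ are nonnegative on this disc, and $\Gamma\gtrsim k$ for $|x|\leq1$ by Lemma \ref{ring}(3). So $\Gamma$ contributes at least a constant times $r_0^{k+2}$. The term $1-\cos\theta$ contributes $O(r_0^{k+2}/k)$. Hence the main term is $\gtrsim r_0^k$.

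Next, $\int_{r\leq\sqrt k}|JV\varphi_1|\lap k^{k/2}\ve=k^{-k/2}r_0^k$. By Lemma \ref{ring}(1) we have $|J|(\sin\theta+1-\cos\theta)\lap r_0^k$, and this function is supported in $B_{2k}$. So the term with $\cF_0$ is $\lap\ve r_0^k$. The same bound holds for
\[
\int J\cD\varphi_1=\int(\cos\theta-1)J\,A_k(\cos\theta\,\varphi_1)+\int(1+\tilde V)J(\cos\theta-1)\varphi_1+\int J\sin\theta\,A_0(\sin\theta\,\varphi_1).
\]
These errors are all $o(r_0^k)$. We are left with
\[
r_0^k\lesssim\int|JS'|\lap k^k(|c|+\ve^{1+\beta/2}).
\]
Since $\ve=(r_0/k)^k$, the claim follows. Together with \eqref{fp} it gives $|c|=\ve^{1+o(1)}$.

\textbf{Step 3: the mass balance.}
Let $U=\Psi(\psi)$. By \eqref{fp}, $\mathcal P(U)=-b\sin\theta\,\partial_1\Psi$. The third component of this equation is
\[
a\Lambda Z+\Im(\bar WAW)=2b\sin\theta\,(\sin\theta+O(|\psi|)).
\]
We integrate it against $\chi_R$ with $R=\ve^{\beta-1}$. The right side gives $\kappa b$ with $\kappa>0$. The first term gives
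\[
a\int(2\chi_R+\Lambda\chi_R)(1-Z)=4\pi r_0^2a\,(1+o(1)).
\]
The second term is $\mathcal Q(W,W)$, where $\mathcal Q(f_1,f_2)=\frac1{2i}\int\bar f_2\,[\chi_R,A]f_1$ is a Hermitian form. We have
\[
|[\chi_R,A]f|\lesssim R^{-1}\jp{y/R}^{-2-2s}\|f\|_{W^{1,\infty}},\qquad\text{and}\qquad|[\chi_R,A]f|\lesssim R^{-2s}\|f\|_{L^\infty}\ \text{ on }B_{R/2}.
\]
Write $W=W_c+2\varphi+2F+W_3$, where $F=cf_a+g$, $W_3=-2\psi|\psi|^2/(1+|\psi|^2)$, and $W_c$ is bounded and supported in $B_{2k}$. Then $\mathcal Q(W_c,W_c)=0$. The other terms with $W_c$ are $\lap R^{-2s}\ve$. The remaining terms with $\varphi$ are $\lap R^{-1}\ve^2$, and those with $W_3$ are $\lap R\ve^4$.

Finally $AF=F+ia\Lambda F+c\zeta+G$, so
\[
\mathcal Q(F,F)=\int\chi_R\Big(\frac a2\Lambda|F|^2+\Im(\bar FG)+\Im(\bar Fc\zeta)\Big).
\]
The first two terms are $\lap aR^2\ve^2+R\ve^{3+\beta}$. By \eqref{flux} and the bound on $g$, the last one is $-(\pi^2/s+o(1))|c|^2+O(\ve^{2+\beta/2})$. With our choice of $\beta$, $\gamma$ and $R$, all errors are $O(\ve^{2+\beta/2})$. Therefore
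\[
\kappa b=4\pi r_0^2a\,(1+o(1))-\frac{4\pi^2}s|c|^2(1+o(1))+O(\ve^{2+\beta/2}).
\]
By Step 2 the right side is negative if $a=a_-$ and positive if $a=a_+$. So \eqref{alt} gives $b=0$, and $U$ solves \eqref{prof}. The same identity gives $a=\ve^{2+o(1)}$, which is the stated law for $a$.

\textbf{Step 4: decay.}
Now $k$ is fixed, and constants may depend on it. We know that $U\in W^{N-4,\infty}$ and $U(0)=-e_3$, and that $|U-e_3|\le2|\psi|$ for $r\geq2k$. Since $\Lambda U=-a^{-1}U\wedge(AU+e_3)$ and $\partial_\vartheta U=k\,e_3\wedge U$, the function $r\nabla U$ is a polynomial in $U$, $AU$ and $y/r$.

Suppose $\nabla^iU=O(\jp y^{-\min(i,j)})$ for $i\leq m$. Splitting $U$ with a cutoff adapted to $B_{|y|/2}(y)$ shows that $\nabla^iAU$ has the same bound for $i\leq m-2$. Hence the hypothesis holds with $(m,j)$ replaced by $(m-1,j+1)$. Starting from $(N-4,0)$, we reach the claim after $M$ steps. \qed

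\section{Energy estimates}\label{s:en}
From now on $n\geq2$ is arbitrary and $\ell$ is a large even integer depending only on $n$. Given a weight $\varpi\geq1$ with $|\nabla\varpi|\leq1$, put
\[
\|w\|_{(j)}=\|\varpi^{-2}w\|+\|\varpi^{-1}\nabla w\|+\|\nabla^2w\|_{H^{j-2}} .
\]
Let $u,v:\R^n\to\Sp^2$. We assume that either $w=u-v$, or $u=v$ and $w\cdot v=0$. We also assume
\begin{equation}\label{hyp}
\|u\|_{W^{\ell/2+4,\infty}}\lesssim1,\qquad\varpi^{\min(j,2)}(|\nabla^jv|+|\nabla^jAv|)\lesssim1\ \ (j\leq\ell+2),\qquad\|\varpi^{-1}Aw\|\lesssim\|w\|_{(2)} .
\end{equation}
Set $\mathcal Bw=u\wedge Aw+w\wedge Av$. In the first case this equals $u\wedge Au-v\wedge Av$.

\begin{lemma}\label{energy}
\begin{enumerate}
\item For every $\eta>0$, $|\langle\nabla^\ell\mathcal Bw,\nabla^\ell w\rangle|\leq\eta\|w\|_{(\ell)}^2+C_\eta\|w\|_{(2)}^2$.
\item Suppose also that $|\nabla u|\lesssim m:=\varpi^{-1}+\epsilon_0$, and that $|\nabla^jAv|\lesssim\varpi^{-1-j}$ for $j\leq2$. Then for $j\leq2$,
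\[
|\langle\varpi^{2j-4}\nabla^j\mathcal Bw,\nabla^jw\rangle|\lesssim\|w\|_{(\ell)}\|m\varpi^{j-2}\nabla^jw\| .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Call a term harmless if it has the stated bound. By interpolation, this includes $\|w\|_{(\ell)}\|w\|_{(\sigma)}$ for any $\sigma<\ell$. Let $|\alpha|=\ell$ and $\phi=\partial^\alpha w$, and expand $\partial^\alpha\mathcal Bw$. Terms of the form $\phi\wedge(\cdot)$ are orthogonal to $\phi$. As $2s<2$, all other terms are harmless by \eqref{hyp}, except
\[
\mathrm I=\langle u\wedge A\phi,\phi\rangle,\qquad\mathrm{II}=\langle\partial_ju\wedge A\phi_j,\phi\rangle,\quad\text{where }\phi_j=\partial^{\alpha-e_j}w .
\]
Differentiating the constraints shows that $u\cdot\partial^{\alpha'}w$ is a combination of $w\cdot\partial^{\alpha'}v$ and of the terms $\partial^{\alpha''}w\cdot\partial^{\alpha'-\alpha''}(u+v)$ with $0<\alpha''<\alpha'$. So normal components gain one derivative:
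\begin{equation}\label{normal}
\|u\cdot\phi\|_{H^i}\lesssim\|w\|_{(\ell-1+i)}\quad(i=0,1),\qquad\|u\cdot\phi_j\|_{H^i}\lesssim\|w\|_{(\ell-2+i)}\quad(i=1,2).
\end{equation}
Write $\phi=\phi^\top+(u\cdot\phi)u$. Since $\phi^\top\wedge\partial_ju$ is parallel to $u$,
\[
|\mathrm{II}|\lesssim\|u\cdot\phi\|_{H^1}\|A\phi_j\|_{H^{-1}}+\|\phi\|\big(\|A(u\cdot\phi_j)\|+\|[A,u]\phi_j\|\big).
\]
This is harmless by \eqref{normal} and \eqref{comm}. Next, by skew-symmetry,
\begin{equation}\label{skew}
2\,\mathrm I=\langle[u\wedge,A]\phi,\phi\rangle=\iint K\,\phi\cdot\big((u'-u)\wedge\phi'\big).
\end{equation}
By \eqref{comm} and \eqref{normal}, replacing $\phi$ by $\phi^\top$ costs the harmless quantity $\|u\cdot\phi\|_{H^s}\|\phi\|$. For tangent fields the triple product is $O(|u-u'|^2|\phi||\phi'|)$, since all three vectors are almost orthogonal to $u$. Split $K=\chi_\rho K+(1-\chi_\rho)K$. The first part contributes $O(\rho^{2-2s}\|\phi\|^2)$. The second is smoothing and contributes at most $C_\rho\|\phi\|\|\phi\|_{H^{-1}}$. Taking $\rho$ small proves (1).

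(2) Consider the term \eqref{skew} with $\phi=\partial^\alpha w$, $|\alpha|=2$. We may replace $\phi'$ by $\phi'-\phi$, and $|u-u'|\lesssim|x-x'|m(x)$. So this term is $O(\|\phi\|_{H^1}\|m\phi\|)$. In the term $\partial^\alpha u\wedge Aw$ we may replace $u$ by $v$. This term and all remaining ones, for $j\leq2$, are bounded by the Cauchy--Schwarz inequality, using $\|\nabla Aw\|+\|\varpi^{-1}Aw\|\lesssim\|w\|_{(\ell)}$.
\end{proof}

Short time existence for \eqref{eq} is also treated in \cite{DS}. We need the following form of it.

\begin{proposition}\label{lwp}
Every $u_0\in H^\infty_Q$ has a unique maximal solution $u\in C([0,T):H^\infty_Q)$. It continues as long as $\|u-Q\|_{H^\ell}$ stays bounded, and it depends continuously in $H^\ell$ on $u_0\in H_Q^\infty$.
\end{proposition}
\begin{proof}
Replace $K$ by $(1-\chi_\rho)K$. Then \eqref{eq} is an ODE in each space $Q+H^j$ and preserves $|u|=1$. Lemma \ref{energy}(1), with $\varpi=1$ and $v=Q$, holds uniformly in $\rho$. For every even $j\geq\ell$ it gives
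\[
\tfrac d{dt}\|u-Q\|_{H^j}^2\leq C(\|u\|_{W^{j/2+4,\infty}})\|u-Q\|_{H^j}^2 .
\]
The constant is controlled by the $H^{j-2}$ norm. So all norms stay bounded on a time interval which depends only on the $H^\ell$ norm, and we can let $\rho\to0$. The same lemma, with $v$ a second solution, gives uniqueness and continuous dependence.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:main}
Fix $k,a,U$ from Theorem \ref{profile} with $M=2\ell+10$. Constants may now depend on them. We place the blow-up at $t=0$, and use $\lambda,\tau$ from \eqref{lam} with $\lambda$ small. If $n\geq3$, all functions depend only on $z(x)$. By uniqueness the flow preserves this symmetry.

Unless we write a subscript $x$, derivatives and $A$ are taken in the variable $x/\lambda$, and $L^2$ norms use the measure $\lambda^{-2}dx$. We write $\partial_\tau=\lambda^{2s}\partial_t$, taken at fixed $x$, and we use the weight $\varpi=\jp{z(x)/\lambda}$. The function $|z(x)|$ is the distance to a compact submanifold of codimension two. So Hardy's inequality $\||z|^{-\sigma}f\|_{L^2_x}\lesssim\|f\|_{\dot H^\sigma_x}$ holds for $\sigma=2-2s<1$. This gives the last condition in \eqref{hyp}.

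\subsection{The approximate solution}
Let $\mathsf V(z,t)=\Rot(-\tau)U(z/\lambda)$ be the exact planar solution, and let $\Pi(W,Z)=W/(1+Z)$. Define
\[
v=\mathsf V(z(x),t)\ \text{ for }|z|\leq\tfrac14,\qquad v=\Pi^{-1}\big(\chi(4z)\,\Pi\mathsf V\big)\ \text{ for }|z|\geq\tfrac14,\qquad e=\partial_\tau v+v\wedge Av .
\]

\begin{lemma}\label{approx}
For $j\leq M-4$ we have $|\nabla^jv|\lesssim\varpi^{-j}$ and $|\nabla^jAv|\lesssim\varpi^{-2s-j}$. Moreover $\|e\|_{(\ell)}\lesssim\lambda^{s/2}$.
\end{lemma}
\begin{proof}
The first bound comes from Theorem \ref{profile}. The second follows by splitting the kernel at the scale $\varpi$, with an extra factor $\jp x^{-n}$ because $v=e_3$ for $|z|\geq1/2$. The same bounds hold for $\partial_\tau v$, by the equation for $\mathsf V$. So $|\nabla^je|\lesssim\varpi^{-2s-j}\jp x^{-n}$.

Let $|z(x)|\leq1/8$. If $n\geq3$, rotate so that $x'$ lies on the positive first axis. Then $z(x+h)=z(x)+(h_1,h_n)+O(|h|^2)$. On functions of two variables, the operator $A_x$ of $\R^n$ coincides with the planar operator $A_z$. Hence, for every $n\ge2$,
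\[
|A_xv-A_z\mathsf V|\lesssim\int\min(1,|h|^2/\lambda)|h|^{-n-2s}dh\lesssim\lambda^{-s} .
\]
So $|e|\lesssim\lambda^s$ there, and therefore everywhere. Interpolation on balls of radius $\varpi/2$ gives $|\nabla^je|\lesssim\lambda^{s/2}\varpi^{-s-j}\jp x^{-n/2}$ for $j\leq\ell$, and the claim follows.
\end{proof}

Let $u$ be a solution and $w=u-v$, so that $\partial_\tau w=-\mathcal Bw-e$. Differentiating the weights and the scaling factors in $\|\varpi^{j-2}\nabla^jw\|^2$, $j\leq2$, produces the factor $-2a(1-(2-j)\varpi^{-2})$. For $\|\nabla^\ell w\|^2$ the factor is $-2a(\ell-1)$. Put
\[
\mathcal E=C_0\sum_{j\leq2}\|\varpi^{j-2}\nabla^jw\|^2+\|\nabla^\ell w\|^2\approx\|w\|_{(\ell)}^2 .
\]
In Lemma \ref{energy} choose $\eta$ small, then $C_0$ large, then $\epsilon_0$ small and a radius $R$ large. We obtain
\begin{equation}\label{lyap}
\partial_\tau\mathcal E\leq-a\mathcal E+C\|w\|_{H^2(\varpi\leq R)}^2+C\lambda^s,
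\end{equation}
as long as $|\nabla^jw|\leq\epsilon_0$ for $1\leq j\leq\ell/2+4$. When $n\geq3$, this condition does not follow from Sobolev embedding near the axis $x'=0$. The next lemma supplies it.

\begin{lemma}\label{sup}
Let $\delta\in(s/8,s/4)$. Suppose that $w(\tau_0)$ is supported in $|z|\leq2/3$, and that $\|w\|_{(\ell)}\leq C_1\lambda^\delta$ on $[\tau_0,\tau_1]$. If $\tau_0$ is large depending on $C_1$, then $|\nabla^jw|\leq\lambda^{\delta/4}$ on $[\tau_0,\tau_1]$ for $1\leq j\leq\ell/2+4$.
\end{lemma}
\begin{proof}
A ball of radius $\lambda$ in $\{|x'|\geq1/9\}$ has $\gtrsim\lambda^{2-n}$ disjoint rotated copies. So Sobolev embedding gives $|\nabla^jw|\lesssim\lambda^\delta$ there for $2\leq j\leq\ell-n$. Interpolating with $|w|\leq2$ gives $|\nabla w|\lesssim\lambda^{\delta/2}$ for $|x'|\geq1/8$. If $n=2$ this applies everywhere.

Let $n\geq3$ and $\kappa=\delta/4$. By continuity we may assume the conclusion and must improve it for $|x'|\leq1/8$. In the rest of this proof all norms and derivatives are in the variable $x$. Let $Q_i=\{|x'|\leq\frac18+2^{-i-3},\ |x_n-x_n^0|\leq1+2^{-i}\}$, with $x_n^0$ arbitrary. On $Q_0$ we have $v=e_3$, and $u=e_3$ at the initial time. We claim that
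\begin{equation}\label{iter}
\|u\|_{H^j(Q_i)}\lesssim1+\lambda^{i\kappa/2-j}\qquad\text{for }j\leq\ell-i .
\end{equation}
For $i=0$ this follows from the hypothesis. Assume it for some $i$, let $j\leq\ell-i-1$, and denote the right side by $B$. Take cutoffs $\chi_1,\chi_2$ supported in $Q_i$, with $\chi_1=1$ on $Q_{i+1}$ and $\chi_2=1$ near the support of $\chi_1$. Then $f=\chi_1u$ and $\tilde u=\chi_2u$ satisfy
\[
\partial_tf=-\tilde u\wedge Af+\tilde u\wedge[A,\chi_1]u .
\]
By assumption and interpolation, $\|\nabla\tilde u\|_{L^\infty}\lesssim\lambda^{\kappa-1}$ and $\|A\tilde u\|_{L^\infty}+\|Af\|_{L^\infty}\lesssim\lambda^{\kappa-2s}$. Also $\|\tilde u\|_{H^{j+\sigma}}\lesssim\lambda^{-\sigma}B$ for $0\leq\sigma\leq1$. We use skew-symmetry, the Moser commutator estimate, and \eqref{comm} with $\sigma$ close to $2s-1$. This gives
\[
\tfrac d{dt}\|f\|_{H^j}\lesssim\lambda^{\kappa-1}\|\tilde u\|_{H^{j+\sigma}}+\lambda^{\kappa-2s}B\lesssim\lambda^{3\kappa/4-2s}B .
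\]
Integrating with $dt=\lambda^{2s}d\tau$ proves \eqref{iter} for $i+1$. Now take $i=\lceil2(n+1)/\kappa\rceil$. As $\kappa>1/64$ and $\ell$ is large, Sobolev embedding gives $\lambda^j|\nabla^ju|\lesssim\lambda$ on $Q_i$ for $1\leq j\leq\ell/2+4$. This is the required improvement.
\end{proof}

\subsection{The linearized flow}
Let $\cH$ be the space of fields $\phi:\R^2\to\R^3$ with $\phi\cdot U=0$ and $\|\phi\|_{(\ell)}<\infty$, for the weight $\jp y$. The pointwise projection $\pi_U=1-U\otimes U$ is bounded for this norm, and $\pi_UC_c^\infty$ is dense in $\cH$. Define the planar trace of $w$ by
\[
\tilde w(y)=\chi(4\lambda y)\,\Rot(\tau)w(x),\qquad z(x)=\lambda y .
\]
Then $\|\tilde w\|_{(\ell)}\lesssim\|w\|_{(\ell)}$.

We will use the following compactness property. Consider a sequence of solutions on intervals $[\tau',\tau'+\tau_*]$, with $\tau_*$ fixed and $\tau'\to\infty$. Put $d=\lambda(\tau')^\delta$, with $\delta$ as in Lemma \ref{sup}, and suppose that $\|w\|_{(\ell)}\lesssim d$. By the equation and the Arzel\`a--Ascoli theorem, a subsequence of $\tilde w(\tau'+\cdot)/d$ converges in $C([0,\tau_*]:H^2_{\rm loc})$, and weakly at each time. The limit $\phi\in L^\infty\cH$ solves
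\begin{equation}\label{linflow}
\partial_\tau\phi+a\Lambda\phi+U\wedge A\phi+\phi\wedge(AU+e_3)=0 ,
\end{equation}
where now $\partial_\tau$ is taken at fixed $y$. Indeed, $e/d\to0$ by Lemma \ref{approx}, and $w\cdot(u+v)=0$ gives $\phi\cdot U=0$. To pass to the limit in $Aw$, count rotated copies as before. A ball of radius $\rho$ centered in $\{\varpi\leq\rho\}$, in the variable $x/\lambda$, then satisfies $\int|w|\lesssim\rho^{n+1}\|w\|_{(\ell)}$. So the part $|h|>\rho$ of the kernel contributes $O(\rho^{1-2s}d)$, uniformly along the sequence.

Solutions of \eqref{linflow} in $L^\infty\cH$ are unique. This follows from Lemma \ref{energy} with $u=v=\mathsf V$ and $\ell-2$ in place of $\ell$. They exist for data in $\pi_UC_c^\infty$: apply the compactness property for $n=2$ to nonlinear solutions with $\tilde w(\tau')/d$ converging to these data, which stay bounded by \eqref{lyap}. Passing to the limit in \eqref{lyap} gives
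\begin{equation}\label{LY}
\|\phi(\tau)\|_{(\ell)}^2\leq Ce^{-a\tau}\|\phi(0)\|_{(\ell)}^2+C\int_0^\tau\|\phi\|_{H^2(B_R)}^2\,d\tau' .
\end{equation}
By Gronwall's inequality and density, the flow and \eqref{LY} extend to $\cH$.

Let $\cM$ be the time one map. The last term in \eqref{LY} is the square of a compact seminorm of $\phi(0)$. By Hennion's theorem \cite{H}, a bound $\|\cM^j\phi\|\leq C\kappa^j\|\phi\|+|\phi|_j$ with compact seminorms $|\cdot|_j$ implies that the essential spectral radius is at most $\kappa$. Here $\kappa=e^{-a/2}$. So we can fix $\delta\in(s/8,s/4)$ such that $\cM$ has no spectrum of modulus $e^{-a\delta}$. The spectral projection $P$ onto the spectrum outside this circle has a finite dimensional range $\cH_u$. There is $\delta'\in(\delta,1/4)$ such that, for all large integers $\tau_*$ and $0\leq\tau\leq\tau_*$,
\begin{equation}\label{split}
\|\phi(\tau)\|_{(\ell)}\leq Ce^{-a\delta'\tau}\|\phi(0)\|_{(\ell)}+C_{\tau_*}|P\phi(0)|,\qquad|\cM_*\xi|\geq3|\xi|\ \ \text{for }\xi\in\cH_u .
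\end{equation}
Here $\cM_*=e^{a\delta\tau_*}\cM^{\tau_*}$, and $C$ does not depend on $\tau_*$.

\subsection{Choice of the initial data}
Put $\tau_m=\tau_0+m\tau_*$, $d_m=\lambda(\tau_m)^\delta$ and $q_m=P\pi_U\tilde w(\tau_m)/d_m\in\cH_u$.

\begin{lemma}\label{step}
There is $\tau_*$ such that the following holds for all large $C_2$, and for $\tau_0$ large depending on $C_2$. Suppose that $w(\tau_0)$ is supported in $|z|\leq2/3$, that $\|w(\tau_0)\|_{(\ell)}\leq C_2d_0$, and that $|q_j|\leq1$ for $j\leq m$. Then the solution exists on $[\tau_0,\tau_{m+1}]$ and satisfies $\|w\|_{(\ell)}\leq C_1\lambda^\delta$ there, with $C_1$ depending only on $C_2$ and $\tau_*$. Moreover
\begin{equation}\label{concl}
\|w(\tau_{m+1})\|_{(\ell)}\leq C_2d_{m+1},\qquad|q_{m+1}-\cM_*q_m|\leq1 .
\end{equation}
\end{lemma}
\begin{proof}
We use induction on $m$, so that $\|w(\tau_m)\|_{(\ell)}\leq C_2d_m$. Lemma \ref{sup}, \eqref{lyap} and Gronwall's inequality close a continuity argument for the bound $C_1\lambda^\delta$ on $[\tau_m,\tau_{m+1}]$. Since $\partial_tw$ is then bounded in $L^2_x$, the solution exists on this interval by Proposition \ref{lwp}.

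Suppose that \eqref{concl} fails for a sequence of solutions with $\tau_0\to\infty$. The compactness property with $\tau'=\tau_m$ gives a solution $\phi$ of \eqref{linflow}, with $\|\phi(0)\|_{(\ell)}\leq CC_2$ and $|P\phi(0)|\leq1$. As $P$ has finite rank, $q_{m+1}-\cM_*q_m\to0$. The local term in \eqref{lyap} converges strongly, so \eqref{lyap} and \eqref{split} give
\[
\limsup\frac{\|w(\tau_{m+1})\|_{(\ell)}^2}{d_m^2}\leq CC_2^2e^{-a\tau_*}+C\int_0^{\tau_*}e^{-a(\tau_*-\tau)}\|\phi\|_{(\ell)}^2\,d\tau\leq CC_2^2e^{-2a\delta'\tau_*}+C_{\tau_*}.
\]
Here $C$ does not depend on $\tau_*$ or $C_2$. If we choose first $\tau_*$ and then $C_2$ large, the right side is at most $\frac12C_2^2e^{-2a\delta\tau_*}$. So \eqref{concl} holds far along the sequence, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a linear map $I:\cH_u\to C_c^\infty(\R^2,\R^3)$ with $|P\pi_UI\xi-\xi|\leq|\xi|/8$. Choose a smooth symmetric map $v^\sharp:\R^n\to\Sp^2$, equal to $e_3$ for $|z|\geq2/3$, with $\|v^\sharp-v(\tau_0)\|_{(\ell)}\leq\lambda(\tau_0)$. For $\xi\in\cH_u$ with $|\xi|\leq2$, take as data at time $\tau_0$
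\[
u_0^\xi=\frac{v^\sharp+d_0\Rot(-\tau_0)(I\xi)(z/\lambda(\tau_0))}{|v^\sharp+d_0\Rot(-\tau_0)(I\xi)(z/\lambda(\tau_0))|}.
\]
These maps are smooth and equal to $e_3$ outside a ball. For $C_2$ and $\tau_0$ large, they satisfy the conditions on $w(\tau_0)$ in Lemma \ref{step}, and $|q_0(\xi)-\xi|\leq1/2$.

Let $\Omega_{-1}=\{|\xi|<2\}$ and $\Omega_m=\{\xi\in\Omega_{m-1}:|q_m(\xi)|<1\}$. We show by induction that $q_m$ is continuous on $\overline{\Omega}_{m-1}$, that $|q_m|>1$ on $\partial\Omega_{m-1}$, and that $\deg(q_m,\Omega_{m-1},0)\neq0$. This is clear for $m=0$. If it holds for $m$, then $|q_m|=1$ on $\partial\Omega_m$, and $\deg(q_m,\Omega_m,0)\neq0$ by excision. By Lemma \ref{step} and Proposition \ref{lwp}, $q_{m+1}$ is defined and continuous on $\overline\Omega_m$. On $\partial\Omega_m$ we have $|\cM_*q_m|\geq3$ and $|q_{m+1}-\cM_*q_m|\leq1$. So $|q_{m+1}|\geq2$ there, and $q_{m+1}$ has the same nonzero degree as $\cM_*q_m$.

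Hence the compact sets $\overline\Omega_m$ are nonempty and nested. Take $\xi$ in their intersection. (If $\cH_u=\{0\}$, take $\xi=0$.) By Lemma \ref{step}, the solution with data $u_0^\xi$ exists for all $\tau\geq\tau_0$, that is, up to $t=0$, and $\|w\|_{(\ell)}\lesssim\lambda^\delta$. This gives $w\to0$ uniformly on $|z|\leq R\lambda$ for each $R$, which is (2). By Lemma \ref{sup}, $\lambda\|\nabla_xw\|_{L^\infty}\to0$. Therefore
\[
\lambda\|\nabla_xu(t)\|_{L^\infty}\to\|\nabla U\|_{L^\infty}\in(0,\infty)\qquad\text{as }t\to0^- .
\]
This is (1), and it shows that the solution cannot be continued in $H^\infty_Q$. A translation in time completes the proof.
\end{proof}

\end{document}
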